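\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}
\usepackage{paralist}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\newcommand{\Prim}{\mathrm{Prim}}

\begin{document}

\title{Points, lines, planes, and operators of square zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

In 1948, de Bruijn and Erd\H{o}s compared the number of points in a planar configuration with the number of lines that they span \cite{dBE}:
\begin{quote}
\emph{If $n$ points of a projective plane are not collinear, then at least $n$ lines pass through two or more of them.}
\end{quote}
Motzkin \cite{Motzkin} and Basterfield and Kelly \cite{BK} extended this to points and hyperplanes in higher dimensions, and Greene \cite{Greene} refined the inequality to a matching. The top-heavy conjecture of Dowling and Wilson \cite{DW1,DW2} asked for a similar comparison between any two complementary ranks of a geometric lattice.

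Let $V$ be a vector space of dimension $r$ over an arbitrary field, and let $E$ be a finite set of points of $\mathbb{P}=\mathbb{P}(V)$ that spans $V$. Write $\mathscr{L}$ for the lattice of subspaces spanned by subsets of $E$, and $\mathscr{L}^p$ for the set of its elements of rank $p$. Huh and Wang settled the conjecture for these lattices in the following strong form \cite[Theorem 2]{HW}.

\begin{theorem}\label{Main}
The lattice $\mathscr{L}$ has the following properties.
\begin{enumerate}[(1)]\itemsep 5pt
\item Whenever $0\le p\le k\le r-p$, there is an injection $\iota:\mathscr{L}^p\to\mathscr{L}^k$ with $F\le\iota(F)$ for every $F$. In particular, $|\mathscr{L}^p|\le|\mathscr{L}^k|$.
\item Whenever $0<p<\frac r2$,
\[
0\le|\mathscr{L}^{p+1}|-|\mathscr{L}^p|\le\Big(|\mathscr{L}^p|-|\mathscr{L}^{p-1}|\Big)^{\langle p\rangle},
\]
and some shellable simplicial complex has $h$-vector
\[
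\Big(|\mathscr{L}^0|,\ |\mathscr{L}^1|-|\mathscr{L}^0|,\ \ldots,\ |\mathscr{L}^{p+1}|-|\mathscr{L}^p|\Big).
\]
\end{enumerate}
\end{theorem}

Here $m^{\langle p\rangle}$ is Macaulay's pseudopower \cite[Chapter II]{Stanley}.

We know of three earlier proofs. The original one applies the decomposition theorem and the hard Lefschetz theorem for $\ell$-adic intersection cohomology \cite{BBD}. Braden, Huh, Matherne, Proudfoot, and Wang constructed the intersection cohomology of an arbitrary matroid and proved the conjecture in general by a long induction \cite{Singular}. Amini, Huh, and Larson replaced that induction by a decomposition theorem for Lefschetz modules \cite{AHL}. Their argument develops the perverse filtration, the relative hard Lefschetz theorem, and the relative Hodge--Riemann relations, and its application to matroids takes the Hodge theory of Chow rings as an input.

We give a short proof of Theorem \ref{Main} by linear algebra. One may assume that the field is finite. We verify the Hodge--Riemann relations by hand for the set of \emph{all} points of $\mathbb{P}$, and then remove the points outside $E$ one at a time. The removal is easy because each point acts by an operator of square zero:
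\begin{quote}
\emph{In the Hodge norm of a positive combination $\sum w_iy_i$ of such operators, every term $w_iy_i$ has norm at most $1$.}
\end{quote}
This is Proposition \ref{SquareZero}. As one weight tends to zero, the bound forces the part of the space where hard Lefschetz fails to split off as a direct summand, and we discard it. The tools are the $q$-binomial theorem, the spectral theorem, and the representations of $\mathfrak{sl}_2$. As in \cite{HW}, the Nullstellensatz is used to reach a finite field, and the numerical criteria of Macaulay and Stanley are used for part (2).

Several of the ingredients are borrowed. The reduction in Section \ref{Mobius} is that of \cite{HW}. The plan of placing the graded M\"obius algebra inside a summand that satisfies hard Lefschetz is common to \cite{HW,Singular,AHL}, and the statement of Proposition \ref{Deletion} is a special case of the results of \cite{AHL}. Single-element deletion is the basis of \cite{Semismall}. Huh suggested viewing the intersection cohomology of a binary matroid as a summand of that of a projective geometry \cite[Section 5.3]{FL}; see also \cite{CL}. Square-zero operators on Lefschetz modules appear in \cite[Lemma 3.9]{Constructible}, and the idea of recognizing a subspace by the decay of Hodge norms comes from the theory of degenerating Hodge structures \cite{Schmid,CKS}. Our contribution is the direct argument in Propositions \ref{SquareZero} and \ref{Deletion}, which takes the place of the decomposition theorem. Combined with \cite{AHK}, it also covers matroids that are not realizable; see Remark \ref{AllMatroids}.

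\section{The graded M\"obius algebra}\label{Mobius}

Let $\mathrm{M}$ be a simple matroid of rank $r$ on $E$, with lattice of flats $\mathscr{L}$. We work with the following algebra from \cite{MN,HW}, taking real coefficients.

\begin{definition}
The \emph{graded M\"obius algebra} $B^*(\mathrm{M})$ has one basis element $y_F$ of degree $\rank(F)$ for each flat $F$, with the product
\[
y_Fy_G=\begin{cases}y_{F\vee G}&\text{if $\rank(F\vee G)=\rank(F)+\rank(G)$,}\\ 0&\text{otherwise.}\end{cases}
\]
We write $\deg(a)$ for the coefficient of $y_E$ in an element $a$.
\end{definition}

The algebra is generated by the elements $y_i$ for $i\in E$, and these satisfy $y_i^2=0$. We prove the following statement. When all the weights are $1$, it is \cite[Theorem 6]{HW}.

\begin{theorem}\label{Lefschetz}
Suppose that $\mathrm{M}$ is realizable over a field, and let $L=\sum_{i\in E}w_iy_i$ with all $w_i>0$. Then
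\[
L^{r-2p}:B^p(\mathrm{M})\longrightarrow B^{r-p}(\mathrm{M})
\]
is injective for $0\le p\le\frac r2$.
\end{theorem}

Let us recall why this gives Theorem \ref{Main}. For $p\le k\le r-p$, the map $L^{k-p}:B^p(\mathrm{M})\to B^k(\mathrm{M})$ is injective, so its matrix has a nonzero minor of size $|\mathscr{L}^p|$. The entry indexed by $F\in\mathscr{L}^p$ and $G\in\mathscr{L}^k$ vanishes unless $F\le G$. Any nonzero term in the expansion of the minor therefore defines a map $\iota$ as in part (1).

In particular, $L$ is injective on $B^j(\mathrm{M})$ for $j<\frac r2$. Thus, for $p<\frac r2$, the Hilbert function of $B^*(\mathrm{M})/(L)$ begins with
\[
h_0=1,\qquad h_j=|\mathscr{L}^j|-|\mathscr{L}^{j-1}|\quad\text{for $1\le j\le p+1$.}
\]
By Macaulay's theorem, the Hilbert function of a commutative algebra generated in degree one satisfies $0\le h_{j+1}\le h_j^{\langle j\rangle}$ for $j\ge1$. By a theorem of Stanley, a finite sequence of nonnegative integers that starts with $1$ and satisfies these inequalities is the $h$-vector of a shellable complex \cite[Chapter II, Sections 2 and 3]{Stanley}. This proves part (2).

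\section{The projective geometry and the Hodge norm}

This section contains two preparations for the proof of Theorem \ref{Lefschetz}.

A \emph{Poincar\'e space} of degree $r$ is a finite-dimensional graded real vector space $N=N^0\oplus\cdots\oplus N^r$ with a nondegenerate symmetric bilinear form such that $\langle N^p,N^k\rangle=0$ for $p+k\ne r$. An operator $L$ on $N$ is \emph{symmetric} if $\langle La,b\rangle=\langle a,Lb\rangle$ for all $a$ and $b$.

\begin{definition}
Let $N$ be a Poincar\'e space of degree $r$.
\begin{enumerate}[(1)]\itemsep 5pt
\item A \emph{polarization} of $N$ is a symmetric operator $L$ of degree one that satisfies the Hodge--Riemann relations: for every $p\le\frac r2$,
\[
(-1)^p\langle a,L^{r-2p}a\rangle>0\quad\text{for all nonzero $a$ in }\Prim^p=N^p\cap\ker L^{r-2p+1}.
\]
\item We call $N$ a \emph{Lefschetz module over} a finite set $S$ if it is equipped with commuting symmetric operators $y_i$ of degree one, for $i\in S$, such that $y_i^2=0$ and every positive combination of the $y_i$ is a polarization.
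\end{enumerate}
By a positive combination we always mean one in which all coefficients are strictly positive.
\end{definition}

A polarization has the \emph{hard Lefschetz property}: the map $L^{r-2p}:N^p\to N^{r-p}$ is bijective. Indeed, the two spaces have the same dimension, and a nonzero element of the kernel would violate the inequality in (1). The hard Lefschetz property in turn gives the Lefschetz decomposition
\begin{equation}\label{LD}
N=\bigoplus_{p\le r/2}\ \bigoplus_{j=0}^{r-2p}L^j\,\Prim^p.
\end{equation}
Summands with different indices $p<p'$ are orthogonal, because $L^{r-p-p'}$ kills $\Prim^{p'}$.

\subsection*{The projective geometry}
Let $V$ be an $r$-dimensional vector space over $\mathbb{F}_q$, and let $H(V)$ be the graded M\"obius algebra of the set $\mathbb{P}$ of all its points. It has a basis element $y_U$ for each subspace $U\subseteq V$, and $y_Uy_{U'}$ is $y_{U+U'}$ or $0$ according as $U\cap U'$ is zero or not. Set $\langle a,b\rangle=\deg(ab)$.

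The next proposition is a known special case of \cite[Theorem 1.6]{Singular}; see \cite{MN} for the Lefschetz property. We prove it by a classical computation, compare \cite{Delsarte}, followed by the continuity argument of \cite{McMullen}.

\begin{proposition}\label{Projective}
The algebra $H=H(V)$ is a Lefschetz module over $\mathbb{P}$.
\end{proposition}

\begin{proof}
For a positive combination $L=\sum w_iy_i$ and $p\le\frac r2$, consider the form $Q_p(a,b)=\deg(L^{r-2p}ab)$ on $H^p$. Note that $Q_p(La,Lb)=Q_{p-1}(a,b)$.

First, suppose that all $w_i=1$. Then $Q_p(y_U,y_{U'})$ equals a constant $c>0$ if $U\cap U'=0$, and it is zero otherwise. Put $\mu(T)=(-1)^dq^{d(d-1)/2}$ for a subspace $T$ of dimension $d$. By the $q$-binomial theorem, $\sum_{T\subseteq X}\mu(T)$ is $1$ for $X=0$ and is $0$ for every other subspace $X$. Taking $X=U\cap U'$, we get, for $a=\sum a_Uy_U$ and $b=\sum b_Uy_U$ in $H^p$,
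\[
Q_p(a,b)=c\sum_T\mu(T)\,a(T)\,b(T),\qquad\text{where } a(T)=\sum_{U\supseteq T}a_U.
\]
Let $K\subseteq H^p$ be the orthogonal complement of $LH^{p-1}$ for the dot product $\sum a_Ub_U$, and let $a\in K$. If $\dim T=p-1$, then $Ly_T=q^{p-1}\sum_{U\supset T}y_U$, so $a(T)=0$. Summing these equations over the $(p-1)$-dimensional subspaces that contain a given smaller one, we find that $a(T)=0$ whenever $\dim T<p$. Hence
\[
Q_p(a,b)=(-1)^pc\,q^{p(p-1)/2}\sum_Ua_Ub_U\qquad\text{for $a\in K$ and $b\in H^p$.}
\]
So the decomposition $H^p=LH^{p-1}\oplus K$ is $Q_p$-orthogonal, and $(-1)^pQ_p$ is positive definite on $K$. By induction on $p$, the form $Q_p$ is nondegenerate. Since $\dim H^p=\dim H^{r-p}$, this shows that $H$ is a Poincar\'e space. Finally, $\Prim^p$ is $Q_p$-orthogonal to $LH^{p-1}$, so it lies in $K$. Thus $L$ is a polarization.

Second, we prove the hard Lefschetz property for arbitrary positive weights. The proposition is trivial for $r=0$, and we may assume it in dimension $r-1$. For a hyperplane $W\subset V$, let $\pi_W:H(V)\to H(W)$ be the algebra homomorphism that fixes $y_U$ if $U\subseteq W$ and kills it otherwise. Suppose that $p<\frac r2$ and that $a\in H^p$ satisfies $L^{r-2p}a=0$. Then $\pi_W(a)$ belongs to the space $\Prim^p$ of the polarization $\pi_W(L)$ of $H(W)$, and
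\[
0=\deg(L^{r-2p}a^2)=\sum_W\Big(\sum_{i\notin\mathbb{P}(W)}w_i\Big)\deg\pi_W(L^{r-1-2p}a^2).
\]
The term indexed by $W$ has the sign $(-1)^p$ unless $\pi_W(a)=0$. Hence $\pi_W(a)=0$ for every $W$. As each $p$-dimensional subspace lies in a hyperplane, $a=0$.

Last, the forms $Q_p$ are now nondegenerate for all positive weights, so their signatures do not depend on the weights. The decomposition $H^p=LH^{p-1}\oplus\Prim^p$ is $Q_p$-orthogonal, and the form on its first summand is isometric to $Q_{p-1}$. Therefore the signature of $Q_p$ on $\Prim^p$ does not depend on the weights either, and the first step completes the proof.
\end{proof}

\subsection*{The Hodge norm}
We recall the standard inner product attached to a polarization $L$ of a Poincar\'e space $N$. Let $u,v$ be the standard basis of $\mathbb{R}^2$. Using \eqref{LD}, identify
\[
N=\bigoplus_{p\le r/2}\Prim^p\otimes\operatorname{Sym}^{r-2p}(\mathbb{R}^2),\qquad \frac{L^ja}{j!}=a\otimes\binom{r-2p}{j}u^jv^{r-2p-j}.
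\]
Let $\mathrm{GL}_2(\mathbb{R})$ act on the $p$-th summand by $\det^p$ times its usual action on the symmetric power. Then $\operatorname{diag}(t,1)$ acts on $N^k$ by $t^k$. The standard basis $\mathsf{e},\mathsf{h},\mathsf{f}$ of $\mathfrak{sl}_2$ acts by $L$, by the operator $D$ equal to $2k-r$ on $N^k$, and by an operator $\Lambda$ of degree $-1$. The matrix that exchanges $u$ and $v$ acts by the involution
\[
\star\,L^ja=(-1)^p\frac{j!}{(r-2p-j)!}\,L^{r-2p-j}a,\qquad a\in\Prim^p.
\]
Set $(a,b)=\langle a,\star b\rangle$. The summands of \eqref{LD} are pairwise orthogonal for this form. On each of them the form is symmetric, and it is positive definite by the Hodge--Riemann relations. So it is an inner product, whose norm $\|\cdot\|$ is the \emph{Hodge norm} of $L$.

We write $\dagger$ for adjoints with respect to this inner product. If $y$ is symmetric, then $y^\dagger=\star\,y\,\star$. In particular, $L^\dagger=\star L\star=\Lambda$, and $\Lambda$ is symmetric because $\star$ and $L$ are.

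\begin{proposition}\label{SquareZero}
Let $L$ be a polarization of $N$, and let $y$ be a symmetric operator of degree one that commutes with $L$. Suppose that $y^2=0$ and that $L+sy$ is a polarization for every $s>-1$. Then
\[
\|ya\|\le\|a\|\quad\text{for all $a\in N$.}
\]
Moreover, the operator $A=[y,\Lambda]$ satisfies $A^\dagger=A$, and its eigenspaces $N(\tau)$ are graded subspaces with the following properties.
\begin{enumerate}[(1)]\itemsep 5pt
\item We have $N(\tau)=0$ for $|\tau|>1$, and $\langle N(\sigma),N(\tau)\rangle=0$ for $\sigma+\tau\ne0$.
\item The space $N(0)$ is killed by $y$ and preserved by $L$.
\item For $\tau>0$, we have $yN(-\tau)=N(\tau)$ and $yN(\tau)=0$, and the operator $L-y/\tau$ preserves both $N(-\tau)$ and $N(\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
First, we find the relations satisfied by $y$, $A$, and $y^\dagger$. Let $\mathrm{GL}_2(\mathbb{R})$ act on $\mathfrak{sl}_2$ and on $\End(N)$ by conjugation. Since $[L,y]=0$ and $[D,y]=2y$, there is a map of $\mathfrak{sl}_2$-modules $\phi:\mathfrak{sl}_2\to\End(N)$ with $\phi(\mathsf{e})=y$, and hence $\phi(\mathsf{h})=A$. This map commutes with $\mathrm{SL}_2(\mathbb{R})$. It also commutes with $\operatorname{diag}(t,1)$, because $\phi(\mathsf{e}),\phi(\mathsf{h}),\phi(\mathsf{f})$ have degrees $1,0,-1$. So it commutes with the exchange of $u$ and $v$, which gives $\phi(\mathsf{f})=\star\,y\,\star=y^\dagger$. The equivariance of $\phi$ now says that
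\begin{equation}\label{Linear}
A=[y,\Lambda]=[L,y^\dagger],\qquad[A,L]=2y,\qquad[A,\Lambda]=-2y^\dagger,\qquad[y^\dagger,\Lambda]=0.
\end{equation}
The first relation shows that $A^\dagger=A$. Taking the commutator of $y^2=0$ with $\Lambda$, once and then twice, gives
\begin{equation}\label{Quadratic}
Ay+yA=0,\qquad A^2=yy^\dagger+y^\dagger y.
\end{equation}

The eigenspaces of $A$ are graded because $A$ has degree zero. As a commutator of symmetric operators, $A$ satisfies $\langle Aa,b\rangle=-\langle a,Ab\rangle$, which proves the second half of (1). By \eqref{Quadratic}, both $y$ and $y^\dagger$ map $N(\tau)$ into $N(-\tau)$, and
\begin{equation}\label{Norm}
\|ya\|^2+\|y^\dagger a\|^2=\|Aa\|^2.
\end{equation}
Statement (2) follows from \eqref{Norm} and $[A,L]=2y$. For $\tau\ne0$, the operator $L+y/\tau$ preserves $N(\tau)$, since for $a\in N(\tau)$ we have
\[
A(L+y/\tau)a=(\tau La+2ya)-ya=\tau(L+y/\tau)a.
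\]

Second, we show that the graded subspace $K(\tau)=N(\tau)\cap\ker y^\dagger$ vanishes when $\tau>0$ or $\tau<-1$. By \eqref{Linear}, it is preserved by $\Lambda$. It is also preserved by $L+y/\tau$, because
\[
y^\dagger La=-\tau a\quad\text{and}\quad y^\dagger ya=\tau^2a\qquad\text{for $a\in K(\tau)$.}
\]
The commutator $[L+y/\tau,\Lambda]=D+A/\tau$ therefore has trace zero on $K(\tau)$, where it equals $D+1$. In other words,
\[
\dim K(\tau)+\sum_{p<r/2}(r-2p)\Big(\dim K(\tau)^{r-p}-\dim K(\tau)^p\Big)=0.
\]
But $1/\tau>-1$, so $L+y/\tau$ is a polarization, and its $(r-2p)$-th power maps $K(\tau)^p$ injectively into $K(\tau)^{r-p}$. Every term above is thus nonnegative, and $K(\tau)=0$.

Last, for $a\in N(\tau)$, relation \eqref{Quadratic} and $(y^\dagger)^2=0$ give
\[
\tau^2a=y(y^\dagger a)+y^\dagger ya,\qquad y^\dagger a\in K(-\tau),\qquad y^\dagger ya\in K(\tau).
\]
If $|\tau|>1$, then $K(\tau)=K(-\tau)=0$, so $a=0$. This completes (1), and the bound $\|ya\|\le\|a\|$ follows from \eqref{Norm}. If $\tau>0$, then $K(\tau)=0$, so $N(\tau)=yN(-\tau)$ and $yN(\tau)=0$. We have seen that $L-y/\tau$ preserves $N(-\tau)$. It preserves $N(\tau)$ too, since it agrees there with $L+y/\tau$. This proves (3).
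\end{proof}

\section{Proof of Theorem \ref{Lefschetz}}

We now remove one operator from a Lefschetz module. In the following statement, the form and the operators on a subspace are obtained by restriction.

\begin{proposition}\label{Deletion}
Let $N$ be a Lefschetz module of degree $r$ over $S$, with $N^0$ spanned by a vector $\mathbf{1}$, and let $e\in S$. Suppose that
\[
\langle\mathbf{1},L_0^r\mathbf{1}\rangle\ne0\quad\text{for every positive combination }L_0=\sum_{i\in S\setminus e}w_iy_i.
\]
Then some graded subspace of $N$ containing $\mathbf{1}$ is a Lefschetz module over $S\setminus e$.
\end{proposition}

\begin{proof}
We use induction on $\dim N$. If every $L_0$ is a polarization, we take $N$ itself. Otherwise, fix an $L_0$ that is not, and apply Proposition \ref{SquareZero} to
\[
y=y_e\quad\text{and}\quad L=L_0+y.
\]
All norms below are Hodge norms for this fixed $L$.

For $t>0$, define an operator $g_t$ on $N$ by
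\[
g_t=(1-\tau+t\tau)^{\pm1/2}\quad\text{on $N(\pm\tau)$,}\qquad 0\le\tau\le1.
\]
It preserves the grading and, by Proposition \ref{SquareZero}(1), the form $\langle\ ,\ \rangle$. Conjugation by $g_t$ or by its inverse therefore takes polarizations to polarizations. On $N(-\tau)\oplus N(\tau)$ with $\tau>0$, Proposition \ref{SquareZero}(3) shows that $g_t$ commutes with $L-y/\tau$ and that $g_tyg_t^{-1}=(1-\tau+t\tau)y$. Together with Proposition \ref{SquareZero}(2), this gives
\begin{equation}\label{Conjugation}
g_tLg_t^{-1}=L+(t-1)y=L_0+ty.
\end{equation}
If $N(-1)\oplus N(1)$ were zero, the same formulas would be valid at $t=0$, and $L_0$ would be a polarization. So $N(-1)\oplus N(1)\ne0$.

We claim that $y_i$ preserves $N(-1)$ for each $i\ne e$. The operator $z=w_i\,g_t^{-1}y_ig_t$ is symmetric, has degree one, and has square zero. By \eqref{Conjugation}, it commutes with $L$, and
\[
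L+sz=g_t^{-1}(L_0+sw_iy_i+ty)g_t
\]
is a polarization for every $s>-1$. Proposition \ref{SquareZero}, applied to $L$ and $z$, gives $\|za\|\le\|a\|$. For $a\in N(-1)$ we have $g_ta=t^{-1/2}a$, so
\[
w_i\,\|g_t^{-1}y_ia\|\le t^{1/2}\|a\|.
\]
Let $t$ tend to zero. The eigenspaces $N(\tau)$ are orthogonal for the Hodge inner product, and on each one other than $N(-1)$ the operator $g_t^{-1}$ is a scalar that stays bounded away from zero. Hence $y_ia$ has no component outside $N(-1)$, as claimed.

It follows that $y_i$ also preserves $N(1)=yN(-1)$ for $i\ne e$. Thus $N(-1)\oplus N(1)$ is preserved by $y_i$ for every $i\in S$, including $e$. The same is then true of its orthogonal complement for $\langle\ ,\ \rangle$, which is
\[
N'=\bigoplus_{|\tau|<1}N(\tau).
\]
The form is nondegenerate on $N'$, and the Hodge--Riemann relations pass to invariant subspaces. So $N'$ is a Lefschetz module over $S$, of smaller dimension than $N$.

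Since $N^0$ is one-dimensional, $\mathbf{1}$ lies in a single eigenspace $N(\tau)$. Each of $N(-1)$ and $N(1)$ is isotropic and preserved by $L_0$, whereas $\langle\mathbf{1},L_0^r\mathbf{1}\rangle\ne0$. Therefore $\mathbf{1}\in N'$, and the induction hypothesis applies to $N'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lefschetz}]
The matroid $\mathrm{M}$ is realizable over a finite field, as Rado observed \cite{Rado}. Indeed, take a matrix realizing $\mathrm{M}$, and form the ring generated by its entries and the inverses of its nonzero minors. The quotient of this finitely generated ring by a maximal ideal is a finite field, by the Nullstellensatz, and exactly the same minors vanish in the quotient.

We may thus suppose that $E$ is a spanning subset of $\mathbb{P}=\mathbb{P}(V)$, where $V=\mathbb{F}_q^r$. Sending each flat to its span identifies $B^*(\mathrm{M})$ with the subalgebra of $H(V)$ generated by the $y_i$ for $i\in E$. If $E\subseteq S\subseteq\mathbb{P}$ and all $w_i>0$, then
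\[
\deg\Big(\sum_{i\in S}w_iy_i\Big)^r=r!\sum_I\prod_{i\in I}w_i>0,
\]
where $I$ runs over the bases contained in $S$. Starting from Proposition \ref{Projective}, we can therefore apply Proposition \ref{Deletion} to each point of $\mathbb{P}\setminus E$ in turn. The result is a subspace $N\subseteq H(V)$ that contains $1$ and is a Lefschetz module of degree $r$ over $E$. Being stable under the $y_i$ for $i\in E$, it contains $B^*(\mathrm{M})$. The map $L^{r-2p}$ is injective on $N^p$, and hence on $B^p(\mathrm{M})$.
\end{proof}

This completes the proof of Theorem \ref{Main}. We close with an extension that relies on cited results and was not used above.

\begin{remark}\label{AllMatroids}
Realizability served only to provide a Lefschetz module to start from. For an arbitrary simple matroid $\mathrm{M}$ of rank $r$, add a coloop $0$ to obtain a matroid $\overline{\mathrm{M}}$ on $\overline{E}=E\cup\{0\}$. Its real Chow ring is generated by elements $x_F$, one for each nonempty proper flat $F$. The relations are $x_Fx_G=0$ for incomparable $F$ and $G$, and the equality of the two sums in
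\[
\beta_{ij}=\sum_{i\in F,\ j\notin F}x_F=\sum_{j\in F,\ i\notin F}x_F\qquad\text{for distinct $i,j\in\overline{E}$.}
\]
Multiplying the two sums shows that $\beta_{ij}^2=0$.

By \cite[Theorems 1.4 and 6.19]{AHK}, the Chow ring is a Poincar\'e space of degree $r$ for the form $\deg(ab)$, and $\sum c(F)x_F$ is a polarization whenever $c(\varnothing)=c(\overline{E})=0$ and
\[
c(I)+c(J)>c(I\cap J)+c(I\cup J)\quad\text{for all incomparable $I,J\subseteq\overline{E}$.}
\]
A positive combination $\sum w_{ij}\beta_{ij}$ over unordered pairs has this form, with $c(I)=\frac12\sum_{i\in I,\,j\notin I}w_{ij}$: the two sides of the inequality differ by the sum of the $w_{ij}$ over $i\in I\setminus J$ and $j\in J\setminus I$. So the Chow ring is a Lefschetz module over the set of pairs.

By \cite[Proposition 9]{HW}, the assignment $y_i\mapsto\beta_{0i}$ embeds $B^*(\mathrm{M})$ in the Chow ring. The polynomial $\deg(\sum w_{ij}\beta_{ij})^r$ is homogeneous, has only squarefree monomials, and is positive for positive weights, so its coefficients are nonnegative. A basis of $\mathrm{M}$ gives a nonzero term involving only the variables $w_{0i}$. We may therefore use Proposition \ref{Deletion} to remove every pair that does not contain $0$. This recovers from \cite{AHK} the result of \cite{Singular} that Theorems \ref{Main} and \ref{Lefschetz} hold for all matroids.
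\end{remark}

\begin{thebibliography}{99}

\bibitem{AHK} K. Adiprasito, J. Huh, and E. Katz, \emph{Hodge theory for combinatorial geometries}, Ann. of Math. (2) \textbf{188} (2018), 381--452.

\bibitem{AHL} O. Amini, J. Huh, and M. Larson, \emph{A decomposition theorem for Lefschetz modules}, arXiv:2511.02026.

\bibitem{BK} J. G. Basterfield and L. M. Kelly, \emph{A characterization of sets of $n$ points which determine $n$ hyperplanes}, Proc. Cambridge Philos. Soc. \textbf{64} (1968), 585--588.

\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{Semismall} T. Braden, J. Huh, J. Matherne, N. Proudfoot, and B. Wang, \emph{A semi-small decomposition of the Chow ring of a matroid}, Adv. Math. \textbf{409} (2022), 108646.

\bibitem{Singular} T. Braden, J. Huh, J. Matherne, N. Proudfoot, and B. Wang, \emph{Singular Hodge theory for combinatorial geometries}, J. Amer. Math. Soc., to appear, arXiv:2010.06088.

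\bibitem{dBE} N. G. de Bruijn and P. Erd\H{o}s, \emph{On a combinatorial problem}, Indag. Math. \textbf{10} (1948), 421--423.

\bibitem{CKS} E. Cattani, A. Kaplan, and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. (2) \textbf{123} (1986), 457--535.

\bibitem{CL} R. Cheng and S. Liu, \emph{Kazhdan--Lusztig polynomials of matroids need not be unimodal}, arXiv:2607.24186.

\bibitem{Delsarte} P. Delsarte, \emph{Association schemes and $t$-designs in regular semilattices}, J. Combin. Theory Ser. A \textbf{20} (1976), 230--243.

\bibitem{DW1} T. Dowling and R. Wilson, \emph{The slimmest geometric lattices}, Trans. Amer. Math. Soc. \textbf{196} (1974), 203--215.

\bibitem{DW2} T. Dowling and R. Wilson, \emph{Whitney number inequalities for geometric lattices}, Proc. Amer. Math. Soc. \textbf{47} (1975), 504--512.

\bibitem{FL} L. Ferroni and M. Larson, \emph{Kazhdan--Lusztig polynomials of Dowling geometries}, arXiv:2605.04043.

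\bibitem{Greene} C. Greene, \emph{A rank inequality for finite geometric lattices}, J. Combin. Theory \textbf{9} (1970), 357--364.

\bibitem{HW} J. Huh and B. Wang, \emph{Enumeration of points, lines, planes, etc.}, Acta Math. \textbf{218} (2017), 297--317.

\bibitem{MN} T. Maeno and Y. Numata, \emph{Sperner property and finite-dimensional Gorenstein algebras associated to matroids}, J. Commut. Algebra \textbf{8} (2016), 549--570.

\bibitem{Constructible} \emph{Matroid Chow polynomials and constructible building sets}, preprint, arXiv:2612.08112.

\bibitem{McMullen} P. McMullen, \emph{On simple polytopes}, Invent. Math. \textbf{113} (1993), 419--444.

\bibitem{Motzkin} T. Motzkin, \emph{The lines and planes connecting the points of a finite set}, Trans. Amer. Math. Soc. \textbf{70} (1951), 451--464.

\bibitem{Rado} R. Rado, \emph{Note on independence functions}, Proc. London Math. Soc. (3) \textbf{7} (1957), 300--320.

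\bibitem{Schmid} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem{Stanley} R. Stanley, \emph{Combinatorics and Commutative Algebra}, second edition, Progress in Mathematics \textbf{41}, Birkh\"auser, 1996.

\end{thebibliography}

\end{document}
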